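\documentclass[10pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newcommand{\statement}[2]{\medskip\noindent\textbf{#1:} \textit{#2}\medskip}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\done}{\hfill$\square$\medskip}
\newcommand{\n}{\hat n}
\newcommand{\ad}{\hat a^\dagger}

\begin{document}
\title{Wigner negativity of pure states suffices\\ for quantum computation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a converse to the no-go theorems for Gaussian optics. Linear optics, squeezing and homodyne detection with feed-forward become universal when supplied with copies of any pure non-Gaussian state, or of any member of an open dense set of mixed states. For pure states of a fixed number of modes we also bound the cost. If the state has at most $E$ photons on average and lies at trace distance $d$ from the states with non-negative Wigner function, then $\mathrm{poly}(E/d)$ copies per gate suffice, up to logarithmic factors. Classical phase-space sampling reproduces any protocol that uses $o(1/d)$ copies.
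\end{abstract}

\section{Introduction}

Gaussian states, processed by linear optics, squeezing and homodyne detection, can be simulated efficiently on a classical computer~\cite{BSBN,BS}. Bartlett and Sanders~\cite{BS} concluded that a non-Gaussian element is required for optical quantum computation. They left open whether such an element is enough, even when it is a source of single photons. The requirement has since been sharpened to negativity of the Wigner function~\cite{ME,VWFE}, and the cost of simulation has been related to the stellar rank~\cite{CW}. These results give necessary conditions. Universality is known for particular states, but Calcluth \emph{et al.}~\cite{Cal} noted the lack of a sufficient criterion for general states.

Two questions arise. Which states make the Gaussian devices universal? And how many copies are needed when the state is only slightly non-Gaussian?

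For pure states we answer the first question completely. Every pure non-Gaussian state is universal, with no assumption on its energy, and the conclusion extends to an open dense set of mixed states (Theorem~1). Our main result (Theorem~2) answers the second question up to a polynomial. For pure states of polynomial energy, the cost is governed by the distance to the states with non-negative Wigner function. The necessary condition of~\cite{ME,VWFE} is therefore also sufficient, at the level of polynomial overhead. Both proofs extract single photons from zeros of the Husimi function. The main work is to show that Wigner negativity forces a zero that is simple and can be reached with appreciable probability.

\section{Computing: protocols and resources}

A \emph{Gaussian protocol} is a finite circuit of vacuum inputs, Gaussian unitaries and homodyne detectors, with efficient classical feed-forward. Modes may be stored without loss, rerouted or discarded. Detectors are ideal unless an efficiency is specified. The protocol also receives copies of a known state $\rho$ of $m$ modes, and its settings may depend on $\rho$. It \emph{heralds} a state if it outputs that state conditioned on an event of positive probability. Distances between states are trace distances, $\frac12\|\rho-\sigma\|_1$. The letters $C$ and $c$ denote positive constants that depend only on $m$ and may change from line to line.

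\subsection{Computational cost}

\textbf{Definition (magic state):} A state $\rho$ such that the output of any qubit circuit of $L$ gates can be sampled, to total variation distance $\epsilon$, by a Gaussian protocol with $O(L\,\mathrm{polylog}(L/\epsilon))$ elements and copies of $\rho$. The implied constant may depend on $\rho$.

\medskip
A magic state yields ``proper quantum computation'' in the sense of~\cite{BS}, unless quantum circuits themselves can be simulated efficiently.

We use the threshold theorem for local noise of Aliferis, Gottesman and Preskill~\cite{AGP}, in the form recalled in~\cite{AKP}. It compiles a circuit of $L$ gates into one with $O(L\,\mathrm{polylog}(L/\epsilon))$ locations under reliable classical control. Each location is a preparation of $|0\rangle$, a $Z$ measurement, or an identity, Hadamard, phase, $\pi/8$ or CNOT gate. Suppose the final vector of qubits and environment is a sum of terms, each labelled by a set of faulty locations. A faulty location may apply any operator to its own qubits and the environment, while the others act ideally on the qubits. The theorem gives a constant $\epsilon_0>0$ such that the output is correct to within $\epsilon$ provided that, for every set $I$ of locations,
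\begin{equation}\label{local}
\big\|\text{sum of the terms faulty throughout }I\big\|\le\epsilon_0^{|I|}.
\end{equation}

\subsection{Classical simulation of optical protocols}

Let $\n$ be the total photon number, $\Pi=(-1)^{\n}$ the parity and $D(\alpha)$ the displacement operator. The Wigner function of $\rho$ is $(2/\pi)^m\,\mathrm{tr}\,\rho\Pi_\alpha$, where $\Pi_\alpha=D(\alpha)\Pi D(\alpha)^\dagger=D(2\alpha)\Pi$. Call a state \emph{Wigner-positive} if this function is non-negative. Gaussian protocols preserve this property, also after heralding. On Wigner-positive inputs they are simulated by sampling phase-space points and following them through the circuit~\cite{ME,VWFE}.

\medskip
\noindent\textbf{Definition (Wigner distance):} $d(\rho)$ is the infimum of the trace distances from $\rho$ to Wigner-positive states.

\medskip
Clearly $d(\rho)\ge-\frac12\mathrm{tr}\,\rho\Pi_\alpha$ for every $\alpha$, so one negative value of the Wigner function bounds $d$ from below. By Hudson's theorem~\cite{Hud,SC}, a pure state has $d=0$ exactly when it is Gaussian.

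A protocol using $k$ copies has an output distribution within $kd(\rho)$ of distributions produced by phase-space sampling. It also obeys a simple bound, of the kind familiar from the resource theory of negativity~\cite{Alb,TZ}. If it heralds a state within $1/4$ of the single photon $|1\rangle$ with probability $p$, then
\begin{equation}\label{converse}
p\le4k\,d(\rho).
\end{equation}
Indeed, the unnormalized output has parity at most $-p/2$. Replacing $\rho$ by a Wigner-positive $\sigma$ makes this parity non-negative, and changes it by at most $k\|\rho-\sigma\|_1$.

\section{Optical realizations of universal computation}

Gaussian protocols are known to be universal with Gottesman--Kitaev--Preskill (GKP) states~\cite{GKP,Men,Bar}, which can be bred from cat states~\cite{WT}. Single photons and homodyne conditioning produce arbitrary one-mode states~\cite{Ete}, so the universality of single photons is to be expected from these works. The closest earlier result on general resources is that of Marek and Fiur\'a\v{s}ek~\cite{MF}. They showed that pure non-Gaussian states with a finite Fock expansion suffice for probabilistic state engineering, and they left other states as an open problem.

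Analogues of Theorem~1 hold for pure states of qubits~\cite{Rei} and of fermions~\cite{Heb}. For odd prime qudits, Prakash~\cite{Pra} has shown that negativity suffices when Wigner-positive ancillas are free. Here the only free states are Gaussian. We know of no earlier counterpart of Theorem~2.

\subsection{Extracting single photons}

The Bargmann function of a vector $\psi$ is the entire function $F_\psi(z)=\langle0|e^{z\cdot\hat a}|\psi\rangle$ on $\mathbb C^m$. On it $\hat a$ acts as $\partial_z$ and $\ad$ as $z$, and
\[
\langle\alpha|\psi\rangle=e^{-|\alpha|^2/2}F_\psi(\bar\alpha),\qquad
\|\psi\|^2=\pi^{-m}\!\int|F_\psi|^2e^{-|z|^2}d^{2m}z .
\]
In particular $|F_\psi(z)|\le\|\psi\|e^{|z|^2/2}$. Let $P_n$ project onto $n$ photons, and write $\psi_n=\langle n|\psi\rangle$ for one mode. For a unit vector $\mathbf e\in\mathbb C^m$, let $\psi_{\mathbf e}$ be the one-mode vector with Bargmann function $F_\psi(z\mathbf e)$. It is obtained from $\psi$ by an interferometer followed by projection of $m-1$ modes onto the vacuum.

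Zeros of $F_\psi$ are the known signature of non-Gaussian pure states~\cite{Hud,LB,CMG}. We measure the strength of a \emph{simple} zero by
\[
s(\psi)=\sup\{\|P_1U\psi\|:\ U\text{ a Gaussian unitary},\ P_0U\psi=0\},
\]
with $s=0$ if no such $U$ exists. This quantity is invariant under Gaussian unitaries and scales like a norm. It satisfies $s(\psi_{\mathbf e})\le s(\psi)$, because $U$ may act on one mode only.

\statement{Lemma 1}{For one mode, (a) $s(t^{\n}\psi)\le s(\psi)$ for $0<t\le1$; (b) $s$ is lower semicontinuous in norm; (c) $s(\psi)>0$ if $\psi\ne0$ and $\psi_0=0$.}

\pf (a) The Bargmann functions of $U^\dagger|0\rangle$ and $U^\dagger|1\rangle$ span the affine multiples of one Gaussian function. Since $t^{\n}$ replaces $z$ by $tz$, there is a Gaussian unitary $V$ with
\[
t^{\n}U^\dagger|0\rangle=x_0V^\dagger|0\rangle,\qquad
t^{\n}U^\dagger|1\rangle=x_1V^\dagger|0\rangle+x_2V^\dagger|1\rangle .
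\]
Here $x_0\neq0$, and $|x_2|\le1$ because $t^{\n}$ is a contraction. If $\langle0|Ut^{\n}\psi\rangle=0$, then $\langle0|V\psi\rangle=0$ and $|\langle1|Ut^{\n}\psi\rangle|\le|\langle1|V\psi\rangle|$.

(b) Suppose $F_{U\psi}$ has a simple zero at $0$ and $\psi^{(j)}\to\psi$. By Hurwitz's theorem, $F_{U\psi^{(j)}}$ has a zero $z_j\to0$. Displacing this zero to the origin gives $s(\psi^{(j)})\ge e^{-|z_j|^2/2}|F'_{U\psi^{(j)}}(z_j)|$, which tends to $|F'_{U\psi}(0)|$.

(c) Let $k\ge1$ be the least index with $\psi_k\ne0$. Then $t^{-k}t^{\n}\psi\to\psi_k|k\rangle$ as $t\to0$. The Bargmann function of a squeezed $|k\rangle$ is a Gaussian times a rescaled Hermite polynomial of degree $k$, whose zeros are simple. Thus $s(|k\rangle)>0$, and (a) and (b) give the claim. \done

A simple zero can be converted into a photon.

\statement{Lemma 2}{Let $\psi$ be a unit vector with $P_0U\psi=0$ and $\|P_1U\psi\|=x>0$, and let $0<\epsilon\le1$. Applying $U$, linear optics and homodyne detection to one copy heralds a state within $\epsilon$ of $|1\rangle$, with probability at least $c(\epsilon x)^{4m+4}$.}

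\pf Use an interferometer to put the one-photon component of $U\psi$ in the first mode. Pass that mode through a beam splitter of amplitude transmissivity $t=\epsilon x/4$, and heterodyne the reflected beam and the other $m-1$ modes. The outcome $w\in\mathbb C^m$ leaves an unnormalized vector $v_w$ and has density $\pi^{-m}\|v_w\|^2$. We have $\|v_0-tx|1\rangle\|\le t^2$ and $\|v_w-v_0\|\le\||w\rangle-|0\rangle\|\le|w|$. Accept when $|w|\le t^2$. Then $\|v_w-tx|1\rangle\|\le\epsilon tx/2$, which gives the stated accuracy. The probability is at least $(t^{4m}/m!)(tx/2)^2$. \done

To find zeros we use Carath\'eodory's coefficient inequality in the following form. If $f$ is holomorphic and zero-free for $|z|<R$, and $|f|\le|f(0)|e^{BR^2}$ there, then
\begin{equation}\label{cara}
\log\frac{f(z)}{f(0)}=\sum_{k\ge1}b_kz^k,\qquad|b_k|\le2BR^{2-k}.
\end{equation}
If $F_\psi$ has no zeros at all, apply~(\ref{cara}) on each line through the origin with $B=1$ and $R\to\infty$. It follows that $\log F_\psi$ is quadratic. This recovers the known fact that every pure non-Gaussian state is orthogonal to a coherent state.

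\subsection{Sufficiency of non-Gaussian states}

\statement{Theorem 1 (Universality of Pure Non-Gaussian States)}{Let $\rho$ be a state of finitely many modes with $\langle g|\rho|g\rangle=0$ for some pure Gaussian state $g$; for example, any pure non-Gaussian state. Then $\rho$ is magic. So is every state in some trace-norm neighbourhood of $\rho$, even with homodyne detectors of any efficiency above a threshold $\eta(\rho)<1$.}

The proof turns $\rho$ into photons, photons into a fixed multimode state, and that state into gates. The next lemma adapts to homodyne detection the use of Waring decompositions by Aralov \emph{et al.}~\cite{Ara}.

\statement{Lemma 3}{Any pure state of finitely many modes can be heralded, to any accuracy, from finitely many single photons by passive linear optics and homodyne detection.}

\pf It suffices to treat a target whose Bargmann function is a polynomial $P(z)$ of degree at most $n$, with $n\ge1$. The $n$th powers of affine forms span these polynomials, so $P=\sum_{j=1}^J\lambda_j(z)^n$ with $\lambda_j$ affine. Introduce one more mode with variable $y$. Then $\prod_j(y^n+\lambda_j(z)^n)$ is a product of affine forms, and $P$ is its coefficient of $y^\nu$, where $\nu=n(J-1)$.

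Any product $\prod_i(\Lambda_i(z)+v_i)$, with $\Lambda_i$ linear, can be prepared as follows. Choose $\theta>0$ so that $\theta\Lambda$ is a contraction. Splitting a photon and projecting one arm onto a coherent state gives $z_i+\theta v_i$. An interferometer having $\theta\Lambda$ as a block, with vacuum inputs and vacuum projections on the extra ports, then substitutes $\theta\Lambda_i(z)$ for $z_i$.

In particular we can prepare $|\nu\rangle$. Mix it with mode $y$ on a balanced beam splitter and measure $\hat q_1-\hat q_2$ and $\hat p_1+\hat p_2$. This realizes the measurement $\pi^{-1}D(w)|\nu\rangle\langle\nu|D(w)^\dagger$ on mode $y$~\cite{LP}, and the outcome $w=0$ selects $P$.

Every projection used is of this form, with $\nu=0$ for heterodyne detection. The output vector therefore depends continuously on the outcomes, and at their nominal values it is a non-zero multiple of the target. Accept a small ball around those values. \done

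The next lemma combines gate teleportation~\cite{GC} with a subsystem form of the GKP code~\cite{GKP,SDG}.

\statement{Lemma 4}{There is a pure state $\Psi$ of finitely many modes such that every state sufficiently close to $\Psi$ is magic. Only beam splitters, displacements and homodyne detectors of efficiency sufficiently close to $1$ are needed.}

\pf Write $x=\sqrt\pi\,[x]+\{x\}$, with $[x]$ the integer nearest to $x/\sqrt\pi$, and take $[\hat q,\hat p]=i$. The operators $Z=(-1)^{[\hat q]}$ and $X=(-1)^{[\hat p]}$ are odd functions of the anticommuting unitaries $e^{i\sqrt\pi\hat q}$ and $e^{i\sqrt\pi\hat p}$, so they anticommute. The remainders $\{\hat q\}$ and $\{\hat p\}$ are even functions of the same unitaries, so they commute with $X$, $Z$ and each other. A mode thus factors as $\mathbb C^2\otimes\mathcal K$, with the remainders acting on $\mathcal K$. Their joint spectrum is a full square, as the Zak transform shows~\cite{Zak}.

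Call a mode \emph{good} if both remainders are at most $\sqrt\pi/8$ in modulus. Encode a qubit by tensoring it with one fixed good vector of $\mathcal K$. The two displacements above apply $Z$ and $X$ to the qubit and keep the mode good. On two good modes, rounding the measured values of $\hat q_1-\hat q_2$ and $\hat p_1+\hat p_2$ gives exactly $Z_1Z_2$ and $X_1X_2$, even with reading errors below $\sqrt\pi/4$. This is a Bell measurement. Likewise $\hat q$ gives $Z$.

Let $T$ be the $\pi/8$ gate. Take $\Psi$ to be the product of an encoded $|0\rangle$ and the encoded Choi states of the gates listed in Section~2.1 and of the Clifford gates $T\sigma T^\dagger$, for Pauli operators $\sigma$. Teleportation through the Choi state of $V$ applies $V\sigma$ for a known $\sigma$. If $V$ is Clifford, displacements correct this to $V$. If $V=T$, we first teleport once more through $T\sigma T^\dagger$. Each location, including an identity, thus uses one copy of $\Psi$, whichever gate the classical control selects. Its output modes always come from that copy.

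Inefficient detectors add independent Gaussian reading errors, whose variance vanishes as the efficiency tends to $1$. Include these variables in the resource of each location, and purify it. The resource is then the sum of an ideal unit vector, with state $\Psi$ and reading errors below $\sqrt\pi/4$, and an error vector of norm at most $\delta$. The hypotheses let us make $\delta$ as small as we wish.

Dilate the protocol to an isometry and expand every resource into these two parts. In each term, declare faulty the locations carrying an error vector and their immediate successors. Any other location has an ideal resource and good inputs. It therefore acts ideally on the qubits, with the factors $\mathcal K$ counted as environment.

Whether a term is faulty throughout $I$ depends only on $I$ and its immediate predecessors, at most $3|I|$ locations. At least $|I|/3$ of these must carry error vectors. Leaving all other resources unexpanded, we bound the left side of~(\ref{local}) by $2^{3|I|}\delta^{|I|/3}$. Hence~(\ref{local}) holds for $\delta\le(\epsilon_0/8)^3$. \done

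\noindent\emph{Proof of Theorem 1.} After a Gaussian unitary, $g$ is the vacuum. Write $\rho=\sum_j|\psi^j\rangle\langle\psi^j|$, so that every $F_{\psi^j}$ vanishes at $0$. Choose $\mathbf e$ such that $\rho_{\mathbf e}=\sum_j|\psi^j_{\mathbf e}\rangle\langle\psi^j_{\mathbf e}|\ne0$, and let $k\ge1$ be its lowest occupied Fock level. As $t\to0$, the operator $t^{-2k}t^{\n}\rho_{\mathbf e}t^{\n}$ tends in trace norm to a positive multiple of $|k\rangle\langle k|$. The beam splitter and heterodyne measurement in the proof of Lemma~2, with small $t$ and a small enough window, therefore herald $|k\rangle$ to any accuracy.

Lemmas~1(c) and~2 convert $|k\rangle$ into a photon, and Lemma~3 converts photons into $\Psi$. Each heralding stage is continuous in its input. Fixing the accuracies from the last stage backwards gives one finite circuit that heralds a state close enough to $\Psi$ for Lemma~4, with constant probability.

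The unnormalized output of this circuit is continuous in $\rho$. It is also continuous at unit detector efficiency, by dominated convergence, because the boundaries of the windows have probability zero. So the same circuit works for nearby states and efficiencies. Finally, $N$ successes take $O(N+\log(1/\epsilon))$ attempts, except with probability $\epsilon$. \done

\statement{Corollary 1}{Single photons, passive linear optics, displacements and homodyne detection with feed-forward are universal. Moreover, for each $m$ the magic states contain an open dense set.}

The first statement follows from Lemmas~3 and~4, and settles the entry left open in Table~1 of~\cite{BS}. For the second, put $Q=1-|\alpha\rangle\langle\alpha|$. For any $\rho$, the normalized state $Q\rho Q$ meets the hypothesis of Theorem~1 and tends to $\rho$ as $|\alpha|\to\infty$.

\subsection{Sufficiency of Wigner negativity}

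Theorem~1 gives no control of the overhead as the state varies. A zero may lie where the state has exponentially small amplitude, or in a tight cluster of other zeros. The following theorem shows that a suitably chosen zero avoids both difficulties.

\statement{Theorem 2 (Polynomial Cost of Universality)}{Let $\psi$ be a pure state of $m$ modes with $\langle\n\rangle\le E$, where $E\ge2$, and with $d=d(\psi)>0$. There is a constant $C$, depending only on $m$, such that
\begin{equation}\label{main}
s(\psi)\ge(d/E)^C .
\end{equation}
Consequently, for $0<\epsilon\le1/4$:
(i) the best probability $p$ with which a Gaussian protocol heralds a state within $\epsilon$ of $|1\rangle$ from one copy satisfies
\[
(\epsilon d/E)^C\le p\le4d;
\]
(ii) any qubit circuit of $L$ gates can be sampled to within $\epsilon$ using $(E/d)^CL\,\mathrm{polylog}(L/\epsilon)$ copies and optical elements, with squeezing factors and displacements at most $(E/d)^C$.}

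The proof has two stages. Lemma~6 shows that $\psi$ either has an accessible zero or is exponentially close to being Wigner-positive. Lemma~7 turns an accessible zero into a non-Gaussian state of logarithmically small energy, to which the argument applies again. We first bound the Gaussian unitaries that can occur. Write the action of $U$ on the vector of quadratures as $\hat{\mathbf x}\mapsto M\hat{\mathbf x}+v$.

\statement{Lemma 5}{If $\psi$ is a unit vector with $\langle\n\rangle\le E$, $E\ge2$, and $\|(P_0+P_1)U\psi\|\ge x>0$, then $\|M\|$ and $|v|$ are at most $(E/x)^C$.}

\pf Some unit vector $\phi$ with at most one photon has $|\langle\phi|U\psi\rangle|\ge x$. Every projector $Q$ then satisfies
\begin{equation}\label{split}
x\le\|Q\phi\|+\|(1-Q)U\psi\|.
\end{equation}
A normalized quadrature has second moment at most $3E$ in $\psi$. In $\phi$ it has bounded second moment and bounded probability density. Put $y=2\sqrt{3E}/x$.

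The least singular value of the symplectic matrix $M$ is $1/\|M\|$. So in $U\psi$ some quadrature lies in an interval of length $2y/\|M\|$, except with probability $x^2/4$. Taking $Q$ for this interval gives $x/2\le C\sqrt{y/\|M\|}$. Similarly, the quadrature along $v$ lies within $y\|M\|$ of $|v|$, except with probability $x^2/4$. Then~(\ref{split}) gives $|v|\le y\|M\|+C/x$. \done

\statement{Lemma 6}{Let $\psi$ be a unit vector with $\langle\n\rangle\le E$, $E\ge2$. Let $R^2\ge C_1\log E$, with $C_1$ large enough in terms of $m$. Then at least one of the following holds.
(A) Some one-mode vector $\chi$ has $\|\chi\|\le1$, $s(\chi)\le s(\psi)$ and $|F_\chi(0)|\ge e^{-2R^2}$, and $F_\chi$ has a zero in $|z|\le R$.
(B) $d(\psi)\le e^{-cR^2}$, and $\psi$ is within $C/R$ in norm of a Gaussian unit vector.}

\pf The heterodyne outcome of $\psi$ has second moment at most $E+m$, so some coherent state has overlap at least $E^{-C}$ with $\psi$. By Lemma~5 and compactness, the largest overlap with a pure Gaussian state is attained. Both alternatives are invariant under Gaussian unitaries, so we may take this state to be the vacuum. Then
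\[
A:=F_\psi(0)\ge E^{-C}\ge e^{-R^2},\qquad\langle\n\rangle\le E^C,\qquad P_1\psi=P_2\psi=0 .
\]
The energy bound comes from Lemma~5. The last equalities express stationarity of the overlap under displacement and squeezing. Assume from now on that (A) fails.

\emph{Step 1: squeezing without zeros.} Fix $\mathbf e$, let $S(r)=\exp[r(\hat a^{\dagger2}-\hat a^2)/2]$, and let $f(r,z)$ be the Bargmann function of $S(r)\psi_{\mathbf e}$. It obeys $\partial_rf=\frac12(z^2-\partial_z^2)f$. Let $[0,r_*]\subseteq[0,R^2]$ be the maximal interval on which $|f(r,0)|\ge e^{-2R^2}$. On this interval $f$ has no zero in $|z|\le R$, since (A) fails.

Put $h=\log f$ and $h_k=\partial_z^kh(r,0)$. By~(\ref{cara}) with $B=3$,
\begin{equation}\label{hk}
|h_k|\le6\,k!\,R^{2-k}\qquad(k\ge1).
\end{equation}
The equation for $h$ is $\partial_rh=\frac12(z^2-h''-h'^2)$. With $\Delta=h_2-\tanh r$, it gives
\begin{align*}
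\dot h_0&=-\tfrac12(h_2+h_1^2),\\
\dot h_1&=-(\tanh r+\Delta)h_1-\tfrac12h_3,\\
\dot\Delta&=-(2\tanh r+\Delta)\Delta-h_1h_3-\tfrac12h_4 ,
\end{align*}
and initially $h_1=\Delta=0$.

As long as $|h_1|,|\Delta|\le1/4$, both damping coefficients have real part at least $\tanh r-1/4$. Their integrals over $[r',r]$ have real part at least $\frac34(r-r')-\log2$. The forcing terms are $O(1/R)$ by~(\ref{hk}), so integration gives $|h_1|,|\Delta|\le C/R$. For large $R$ this is below $1/4$, and the bound persists on all of $[0,r_*]$. Hence $|\dot h_0|\le2/3$ and $|f(r,0)|\ge e^{-R^2-2r/3}>e^{-2R^2}$. This forces $r_*=R^2$.

For $0\le r\le R^2$ and $|z|\le R/2$ we now have
\[
\big|h-h_0-\tfrac12z^2\tanh r\big|\le C(|z|+|z|^3)/R .
\]
Put $\ell=bR$, with $b$ a small constant, and take $z=i\ell$. The quadratic term is non-positive and $\mathrm{Re}\,h_0\le0$, so $|f(r,i\ell)|\le e^{\ell^2/4}$. In terms of the squeezed coherent state $g(r)=S(-r)D(-i\ell)|0\rangle$, this reads
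\begin{equation}\label{probe}
|\langle g(r)|\psi_{\mathbf e}\rangle|\le e^{-\ell^2/4}\qquad\text{for all }\mathbf e\text{ and }0\le r\le R^2 .
\end{equation}

\emph{Step 2: large photon numbers.} Replace $\mathbf e$ by $e^{i\theta}\mathbf e$ in~(\ref{probe}) and take Fourier coefficients in $\theta$. This gives $|g_n(r)|\,|\psi_{\mathbf e,n}|\le e^{-\ell^2/4}$.

Fix $n$ with $2\ell^2\le n\le e^{R^2}$. Let $m_n(r)$ be the sum of $|g_j(r)|^2$ over the $j\le n$ with the same parity as $n$. The equation $\dot g=\frac12(\hat a^2-\hat a^{\dagger2})g$ makes its derivative telescope:
\[
|\dot m_n|=\sqrt{(n+1)(n+2)}\,|\mathrm{Re}\,\bar g_ng_{n+2}|\le(n+2)|g_n| .
\]
At $r=0$ the photon number is Poisson with mean $\ell^2$, so $m_n(0)\ge1/3$ for large $R$. At $r=R^2$ the momentum density of $g$ is at most $e^{-R^2}$, whereas a state with at most $n$ photons has $\langle\hat p^2\rangle\le2n+1$. Splitting their overlap at $|\hat p|=e^{3R^2/4}$, as in~(\ref{split}), gives $m_n(R^2)\le1/6$. Some $r$ therefore has $|g_n(r)|\ge1/[6R^2(n+2)]$, and
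\[
|\psi_{\mathbf e,n}|\le6R^2(n+2)e^{-\ell^2/4}.
\]
Averaging over the unit sphere gives the identity
\begin{equation}\label{avg}
\|P_n\psi\|^2=\binom{n+m-1}{n}\,\mathbb E_{\mathbf e}|\psi_{\mathbf e,n}|^2 .
\end{equation}
Sum these bounds up to $n_*=\exp[\ell^2/(4m+8)]$. The weight above $n_*$ is at most $E^C/n_*$. For large $C_1$, the truncation $\phi=\sum_{n\le2\ell^2}P_n\psi$ thus satisfies
\begin{equation}\label{tail}
\|\psi-\phi\|\le e^{-cR^2}.
\end{equation}

\emph{Step 3: small photon numbers.} At $r=0$ we have $h_1=h_2=0$, so $|\log(F_\psi/A)|\le C|z|^3/R$ for $|z|\le R/2$. For $1\le n\le2\ell^2$, apply Cauchy's estimate to $F_\psi(z\mathbf e)/A-1$ on the circle of radius $8\sqrt n$. With $b$ small enough,
\[
|\psi_{\mathbf e,n}|\le A\,8^{-n}\,\frac{Cn^{3/2}}R\,e^{Cbn}\le\frac CR\,A\,4^{-n}\le A\,4^{-n}.
\]
Together with~(\ref{avg}) and~(\ref{tail}), this gives $\|\psi-|0\rangle\|\le C/R$. By the Cauchy--Schwarz inequality, the polynomial $G=F_\phi/A$ also satisfies
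\begin{equation}\label{growth}
|G(z)|\le\sqrt2\,e^{|z|^2/16}\qquad\text{on all of }\mathbb C^m .
\end{equation}

For $|z|\le R/2$ we have $|F_\psi|\ge\frac12e^{-C|z|^2}$ and $|F_\psi-F_\phi|\le e^{-cR^2+|z|^2/2}$. So $G$ has no zeros in a ball of radius proportional to $R$. There $\gamma=\log G$ has no terms of degree below three. By~(\ref{cara}), (\ref{growth}) and Cauchy's estimate, its Hessian has norm at most $C|z|/R$ in a smaller such ball. Fix $0<\delta\le1/32$ with $(1-\delta)^{-m}\le3/2$. There is then $R'=cR$ such that the Hessian has norm at most $\delta$ for $|z|\le2R'$.

\emph{Step 4: the Wigner function.} For $\zeta,\mu\in\mathbb C^m$, let $\xi=e^{-\mu\cdot\ad}e^{\zeta\cdot\hat a}\phi$. Commuting the exponentials through $\Pi$ and ordering them gives
\begin{equation}\label{parity}
\langle\xi|\Pi|\xi\rangle=e^{2|\alpha|^2-|\mu|^2}\langle\phi|\Pi_\alpha|\phi\rangle,\qquad2\alpha=\bar\zeta+\mu .
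\end{equation}
Let $|\alpha|\le R'/4$. By the contraction principle, some $\zeta$ with $|\zeta|\le R'$ solves $2\alpha=\bar\zeta+\nabla\gamma(\zeta)$. Take $\mu=\nabla\gamma(\zeta)$. The vector $\xi'=\xi/(AG(\zeta))$ has Bargmann function $G(z+\zeta)e^{-\mu\cdot z}/G(\zeta)$, which equals $1$ at the origin.

For $|z|\le R'$ its modulus is at most $e^{\delta|z|^2/2}$, by Taylor's theorem. For $|z|\ge R'$ it is at most $\sqrt2\,e^{(1/4+2\delta)|z|^2}$, by~(\ref{growth}). Hence $\|\xi'\|^2\le(1-\delta)^{-m}+o(1)<2$ for large $R$. More than half the weight of $\xi'$ is in the vacuum, so its parity is positive. By~(\ref{parity}), $\langle\phi|\Pi_\alpha|\phi\rangle>0$.

For arbitrary $\alpha$, take $\mu=0$ in~(\ref{parity}). Using~(\ref{growth}),
\[
|\langle\phi|\Pi_\alpha|\phi\rangle|\le2e^{-2|\alpha|^2}\pi^{-m}\!\int e^{|z+2\bar\alpha|^2/8-|z|^2}d^{2m}z\le Ce^{-|\alpha|^2}.
\]
The two estimates give $\langle\phi|\Pi_\alpha|\phi\rangle\ge-Ce^{-cR^2}e^{-|\alpha|^2/2}$ everywhere. The thermal state $\tau$ with $3/2$ photons per mode has $\mathrm{tr}\,\tau\Pi_\alpha=4^{-m}e^{-|\alpha|^2/2}$. So $|\phi\rangle\langle\phi|+Ce^{-cR^2}\tau$ has a non-negative Wigner function. Normalizing it and using~(\ref{tail}) proves (B). \done

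For the second stage, fix constants $N_0\ge2$ and $\delta_0>0$ with the following property. Every complex random variable $y$ with
\begin{equation}\label{ring}
\mathbb E|y|^2=1,\qquad\mathrm{Var}\,|y|^2\le2/N_0,\qquad|\mathbb Ey|\le1/2
\end{equation}
is at total variation distance at least $\delta_0$ from every normal law. Such constants exist. Otherwise a sequence of these variables would converge in law to a possibly degenerate normal law on the unit circle, with mean of modulus at most $1/2$. But a normal law on a circle is a point mass.

Let $\mathcal F$ consist of the one-mode unit vectors $\phi$ with $\phi_0=0$ that either have $\langle\n\rangle\le N_0$, or are at norm distance at least $\delta_0$ from every Gaussian unit vector.

\statement{Lemma 7}{If $\chi$ is as in (A) and $R\ge1$, then some $\phi\in\mathcal F$ has $\langle\n\rangle\le CR^2$ and $s(\chi)\ge e^{-CR^2}s(\phi)$.}

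\pf Displace the zero to the origin, and write $F$ for the resulting Bargmann function of $\chi$. Then $F(0)=0$, and $|F(z_1)|\ge e^{-2R^2}$ for some $|z_1|\le R$. For $0<t<1$, let $\chi_{t,\beta}$ have Bargmann function $F(tz)e^{\beta z}$. With $w=\beta/(1-t^2)$, direct substitution gives
\begin{equation}\label{filter}
\chi_{t,\beta}=e^{|\beta|^2/[2(1-t^2)]}\,D(w)\,t^{\n}D(-tw)\chi .
\end{equation}
For $t^2\le1/2$, Lemma~1 therefore gives $s(\chi_{t,\beta})\le e^{|\beta|^2}s(\chi)$.

Put $t^{-2}=\kappa=e^u$ with $u\ge\log2$, and $\lambda=\beta/t$. Then
\begin{equation}\label{part}
\|\chi_{t,\beta}\|^2=\frac\kappa\pi\int|F(w)|^2e^{2\mathrm{Re}(\lambda w)-\kappa|w|^2}d^2w .
\end{equation}
The logarithm of this expression has positive definite Hessian in $\lambda$ and tends to infinity with $|\lambda|$. It has a unique minimizer, which is smooth in $u$. Let $\beta(u)$ be the corresponding value of $\beta$, $Z(u)$ the minimum of~(\ref{part}), $\phi(u)$ the normalized vector and $N(u)$ its mean photon number. Then $\phi_0=0$, and stationarity gives $\langle\hat a\rangle=0$. By Jensen's inequality,
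\begin{equation}\label{beta}
1\ge\|\chi_{t,0}\|^2=Z\|e^{-\beta\ad}\phi\|^2
=Ze^{|\beta|^2/2}\langle e^{-\beta\ad-\bar\beta\hat a}\rangle\ge Ze^{|\beta|^2/2}.
\end{equation}

\emph{Initial values.} At $u=\log2$, evaluating the Bargmann function at $\sqrt2z_1$ gives $Z\ge e^{-6R^2-3R|\beta|}$. With~(\ref{beta}), this yields $|\beta|\le CR$ and $Z\ge e^{-CR^2}$. Applying~(\ref{filter}) to $2^{\n/4}\chi_{t,\beta}=\chi_{2^{1/4}t,\,2^{1/4}\beta}$ gives $\langle2^{\n/2}\rangle\le e^{CR^2}$. Hence $N\le CR^2$.

\emph{Evolution.} Let $z$ be the random variable with density $\pi^{-1}|F_\phi(z)|^2e^{-|z|^2}$, the conjugate of the heterodyne outcome. It has $\mathbb Ez=0$ and $\mathbb E|z|^2=N+1$. The integral in~(\ref{part}) is a partition function for the statistics $w$ and $|w|^2$, so its logarithmic Hessian is their covariance matrix. After minimizing over $\lambda$, the second derivative in $\kappa$ is the Schur complement $\min_v\mathrm{Var}|w-v|^2$. Since $z=\sqrt\kappa\,w$, we obtain
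\[
\frac{d\log Z}{du}=-N,\qquad\frac{dN}{du}=N+1-\min_{v\in\mathbb C}\mathrm{Var}|z-v|^2 .
\]
Let $\n_v=(\hat a-\bar v)^\dagger(\hat a-\bar v)$. Antinormal ordering gives $\mathrm{Var}|z-v|^2=\mathrm{Var}\,\n_v+N+1+|v|^2$, so
\[
\frac{dN}{du}=-\min_v\big(\mathrm{Var}\,\n_v+|v|^2\big).
\]

Stop at the first $u$ at which $N\le N_0$ or $dN/du\ge-N/4$. Until then $N$ decays at least as fast as $e^{-u/4}$. The stopping time is therefore finite, and $\int N\,du\le CR^2$ up to it. At that time $N\le CR^2$ and $Z\ge e^{-CR^2}$. By~(\ref{beta}),
\[
s(\chi)\ge e^{-|\beta|^2}Z^{1/2}s(\phi)\ge Z^{5/2}s(\phi)\ge e^{-CR^2}s(\phi).
\]

If $N\le N_0$, then $\phi\in\mathcal F$. Otherwise some $v$ has $\mathrm{Var}\,\n_v+|v|^2\le N/4$, and $y=(z-v)/\sqrt{N+1+|v|^2}$ satisfies~(\ref{ring}). Gaussian states have normal heterodyne outcomes, and the total variation distance between outcomes is at most the norm distance between vectors. So $\phi\in\mathcal F$ in this case too. \done

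\noindent\emph{Proof of Theorem 2.} Let $s_*(E)$ be the infimum of $s(\phi)$ over $\phi\in\mathcal F$ with $\langle\n\rangle\le E$. The unit vectors with $\phi_0=0$ and $\langle\n\rangle\le E$ form a compact set. By Lemma~1(b) and~(c), $s_*(E)>0$.

Take $\phi\in\mathcal F$ with $N_0<\langle\n\rangle\le E$. Apply Lemma~6 to it with $R^2=C\log E$, where $C$ is so large that the distance $\delta_0$ excludes (B). Lemma~7 then gives, for a constant $C_2$,
\[
s_*(E)\ge\min\{s_*(N_0),\ E^{-C_2}s_*(C_2\log E)\}.
\]
Choose $E_1\ge\max\{4,N_0\}$ such that $C_2\log E\le\sqrt E$ for $E\ge E_1$. Choose $C_3\ge2C_2$ with $2^{-C_3}\le s_*(E_1)$. Induction over the ranges $E\le E_1^{2^j}$ shows that $s_*(E)\ge E^{-C_3}$ for all $E\ge2$.

Now apply Lemma~6 to $\psi$ with $R^2=C\log(E/d)$, where $C$ is so large that $e^{-cR^2}<d$. This excludes (B), and Lemma~7 gives
\[
s(\psi)\ge e^{-CR^2}s_*(CR^2)\ge(d/E)^C ,
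\]
which is~(\ref{main}).

Choose $U$ attaining at least half of $s(\psi)$. Lemma~5 bounds its squeezing and displacement. Lemma~2 and~(\ref{converse}) give (i). Lemmas~3 and~4 require only a constant number of photons per location on average, of constant accuracy. Repeating the extraction until it succeeds therefore gives (ii). \done

Combining Theorem~2 with Section~2.2 locates the boundary for states that vary with the size $L$ of the computation.

\statement{Corollary 2}{Let $\psi^{(L)}$ be pure states of a fixed number of modes, with mean photon number polynomial in $L$. If $d(\psi^{(L)})\ge1/\mathrm{poly}(L)$, Gaussian protocols of polynomial size with these inputs are universal. If $d(\psi^{(L)})$ decays faster than every inverse polynomial, every such protocol is reproduced, with negligible error, by classical propagation of independent samples from a non-negative Wigner function.}

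Distance from the Gaussian states cannot replace $d$ here. The state with Bargmann function proportional to $1+\delta z^3$ is at distance of order $\delta$ from them. However, (\ref{parity}) with $\mu=0$ shows that its Wigner function is positive for $|\alpha|\le c\delta^{-1/3}$. The thermal admixture of Step~4 then gives $d\le\exp(-c\delta^{-2/3})$ for small $\delta$. By~(\ref{converse}), exponentially many copies are needed for each photon.

\begin{table}[t]
\caption{Computational power of Gaussian protocols with various initial states. In the last two rows the number of modes per copy is fixed and the energy is polynomial.}
\begin{center}
\footnotesize
\begin{tabular}{|l|l|l|}
\hline
\textbf{Initial states}&\textbf{Power}&\textbf{Reference}\\
\hline
Gaussian&Efficiently simulatable&\cite{BSBN,BS}\\
Wigner-positive&Phase-space sampling&\cite{ME,VWFE}\\
GKP states&Universal&\cite{GKP,Bar}\\
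Any pure non-Gaussian state&Universal&Theorem 1\\
An open dense set of mixed states&Universal&Corollary 1\\
Pure, $d\ge1/\mathrm{poly}$&Universal&Corollary 2\\
Pure, $d$ negligible&Phase-space sampling&Corollary 2\\
\hline
\end{tabular}
\end{center}
\end{table}

\section{Discussion}

For a fixed pure input state, the no-go theorem of~\cite{BS} is now exact: Gaussian protocols are efficiently simulatable if the state is Gaussian, and universal if it is not. For pure states of polynomial energy, Wigner negativity also determines the overhead up to a polynomial. Since $d\ge-\frac12\langle\Pi_\alpha\rangle$, one inverse-polynomial negative value of the displaced parity is enough to guarantee universality. Table~1 summarizes these conclusions.

The results concern possibility and scaling, and do not give practical rates. We have not optimized the exponent in Theorem~2, which depends on $m$, and some constants come from compactness. We do not know whether the polynomial dependence on $E$ is needed.

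Mixed states are not fully classified. A photon that survives loss with probability $\eta$ is Wigner-positive for $\eta\le1/2$, and Theorem~1 shows that it is magic for $\eta$ close enough to $1$. Our arguments do not locate the transition between these regimes.

\begin{thebibliography}{99}
\bibitem{BSBN} S.~D. Bartlett, B.~C. Sanders, S.~L. Braunstein and K. Nemoto, Phys. Rev. Lett. \textbf{88}, 097904 (2002).
\bibitem{BS} S.~D. Bartlett and B.~C. Sanders, \emph{Requirement for quantum computation}, J. Mod. Opt. \textbf{50}, 2331 (2003).
\bibitem{ME} A. Mari and J. Eisert, Phys. Rev. Lett. \textbf{109}, 230503 (2012).
\bibitem{VWFE} V. Veitch, N. Wiebe, C. Ferrie and J. Emerson, New J. Phys. \textbf{15}, 013037 (2013).
\bibitem{CW} U. Chabaud and M. Walschaers, Phys. Rev. Lett. \textbf{130}, 090602 (2023).
\bibitem{Cal} C. Calcluth, N. Reichel, A. Ferraro and G. Ferrini, PRX Quantum \textbf{5}, 020337 (2024).
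\bibitem{AGP} P. Aliferis, D. Gottesman and J. Preskill, Quantum Inf. Comput. \textbf{6}, 97 (2006).
\bibitem{AKP} D. Aharonov, A. Kitaev and J. Preskill, Phys. Rev. Lett. \textbf{96}, 050504 (2006).
\bibitem{Hud} R.~L. Hudson, Rep. Math. Phys. \textbf{6}, 249 (1974).
\bibitem{SC} F. Soto and P. Claverie, J. Math. Phys. \textbf{24}, 97 (1983).
\bibitem{Alb} F. Albarelli, M.~G. Genoni, M.~G.~A. Paris and A. Ferraro, Phys. Rev. A \textbf{98}, 052350 (2018).
\bibitem{TZ} R. Takagi and Q. Zhuang, Phys. Rev. A \textbf{97}, 062337 (2018).
\bibitem{GKP} D. Gottesman, A. Kitaev and J. Preskill, Phys. Rev. A \textbf{64}, 012310 (2001).
\bibitem{Men} N.~C. Menicucci, Phys. Rev. Lett. \textbf{112}, 120504 (2014).
\bibitem{Bar} B.~Q. Baragiola, G. Pantaleoni, R.~N. Alexander, A. Karanjai and N.~C. Menicucci, Phys. Rev. Lett. \textbf{123}, 200502 (2019).
\bibitem{WT} D.~J. Weigand and B.~M. Terhal, Phys. Rev. A \textbf{97}, 022341 (2018).
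\bibitem{Ete} J. Etesse, B. Kanseri and R. Tualle-Brouri, arXiv:1409.0852.
\bibitem{MF} P. Marek and J. Fiur\'a\v{s}ek, \emph{Resources for universal quantum state manipulation and engineering}, arXiv:0908.1476.
\bibitem{Rei} B.~W. Reichardt, Quantum Inf. Process. \textbf{4}, 251 (2005).
\bibitem{Heb} M. Hebenstreit, R. Jozsa, B. Kraus, S. Strelchuk and M. Yoganathan, Phys. Rev. Lett. \textbf{123}, 080503 (2019).
\bibitem{Pra} S. Prakash, \emph{Contextuality suffices for quantum computation with noncontextual ancillas}, arXiv:2612.13818.
\bibitem{LB} N. L\"utkenhaus and S.~M. Barnett, Phys. Rev. A \textbf{51}, 3340 (1995).
\bibitem{CMG} U. Chabaud, D. Markham and F. Grosshans, Phys. Rev. Lett. \textbf{124}, 063605 (2020).
\bibitem{Ara} A. Aralov, \'E. Gillet, V. Nguyen, A. Cosentino, M. Walschaers and M. Frigerio, arXiv:2507.19397.
\bibitem{LP} U. Leonhardt and H. Paul, Phys. Rev. A \textbf{47}, R2460 (1993).
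\bibitem{GC} D. Gottesman and I.~L. Chuang, Nature \textbf{402}, 390 (1999).
\bibitem{SDG} M.~H. Shaw, A.~C. Doherty and A.~L. Grimsmo, PRX Quantum \textbf{5}, 010331 (2024).
\bibitem{Zak} J. Zak, Phys. Rev. Lett. \textbf{19}, 1385 (1967).
\end{thebibliography}

\end{document}
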